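\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\def\Wh{{\rm Wh}}
\def\SS{\mathcal S}
\def\OO{\mathcal O}
\def\nn{\mathfrak n}
\def\gR{\mathfrak g_R}
\def\slt{\mathfrak{sl}_t}
\def\mtop{\mathbf m}
\def\ltop{\mathbf l}

\title{Surgery and finite covers of 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the finite covers in which the canonical $4$-dimensional surgery
problems can be solved. The answer is a combinatorial condition on the covering
graph, and it is the same in the smooth and topological categories. For the
Borromean rings, the standard cyclic cover of degree $d\geq2$ is solvable exactly
when $d\neq3$. The condition is necessary for the Whitehead double of any link
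with vanishing linking numbers. As a corollary, there is an unobstructed surgery
problem, with free fundamental group of rank three, which cannot be solved in any
finite cover.
\end{abstract}

\maketitle

\section{Introduction}

Topological surgery works in dimension $4$ for good fundamental groups
\cite{FQ}, a class recently shown to contain all amenable groups \cite{K2}. The
general case reduces to canonical problems with free fundamental group
\cite{F}, \cite[Chapter 12]{FQ}. Let $L$ be an $n$-component link with vanishing
linking numbers. Let $\SS^0(\Wh(L))$ be the zero-framed surgery on its untwisted
Whitehead double, with any signs of the clasps. There is an unobstructed surgery
problem whose solution would be a $4$-manifold with this boundary, homotopy
equivalent to $\vee^nS^1$; see \cite{FT}, \cite[Section 2]{K1}. The canonical
problems are those in which $L$ is one of the \emph{generalized Borromean rings}:
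the links with vanishing linking numbers obtained from the Hopf link by repeatedly
taking Bing doubles and parallel copies.

A connected finite cover $\Gamma\to\vee^nS^1$ determines a cover $\SS_\Gamma$ of
$\SS^0(\Wh(L))$. Call $\Gamma$ \emph{solvable} if $\SS_\Gamma$ bounds a compact
topological $4$-manifold homotopy equivalent to $\Gamma$. Krushkal
\cite[Theorem 1.2]{K1} proved that for the generalized Borromean rings one
particular double cover is solvable, and smoothly so: the cover in which every
generator acts non-trivially. This raises two questions. Which covers are
solvable? Does every link $L$ have a solvable finite cover? We answer the first
for all canonical problems, and the second in the negative.

Let $J=L\cup L'$, where $L'$ is an untwisted parallel copy of $L$. Label the two
ends of the $i$th circle of $\vee^nS^1$ by the components $L_i$ and $L_i'$. A set
of half-edges at a vertex of $\Gamma$ is then a sublink of $J$. A \emph{direction}
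on $\Gamma$ declares one half of each edge to be its \emph{tail} and the other its
\emph{head}. It need not be related to any orientation of the circles. Below,
homotopically trivial and essential are meant in the sense of link homotopy
\cite{M1}.

\begin{defi}\label{admissible}
A direction is \emph{admissible} if the following hold.
\begin{enumerate}
\item[(a)] The tails at each vertex form a homotopically trivial link.
\item[(b)] The edges can be listed as $e_1,e_2,\dots$ so that, for each $i$, the
head of $e_i$ forms a homotopically trivial link with those tails of
$e_i,e_{i+1},\dots$ which lie at the same vertex.
\end{enumerate}
\end{defi}

\begin{thm}\label{main}
Let $L$ be any of the generalized Borromean rings, and let $\Gamma$ be a connected
finite cover of $\vee^nS^1$. The following are equivalent:
\begin{enumerate}
\item $\SS_\Gamma$ bounds a compact smooth $4$-manifold homotopy equivalent to
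$\Gamma$;
\item $\SS_\Gamma$ bounds a compact topological $4$-manifold homotopy equivalent
to $\Gamma$;
\item $\Gamma$ has an admissible direction.
\end{enumerate}
\end{thm}

The two parts of the definition play different roles. A \emph{homology solution}
is a compact $4$-manifold $N$ with boundary $\SS_\Gamma$, together with an
extension $N\to\Gamma$ of the natural map $\SS_\Gamma\to\Gamma$, such that the
pull-back $\widetilde N$ of the universal cover of $\Gamma$ is acyclic. For the
generalized Borromean rings we will see that a homology solution exists exactly
when some direction satisfies (a). The obstruction applies to all links.

\begin{thm}\label{obstruction}
Let $L$ be any link with vanishing linking numbers. If $\Gamma$ has a homology
solution, then it has a direction satisfying {\rm(a)}. If $\Gamma$ is solvable,
then it has an admissible direction.
\end{thm}

We prove the converse when every sublink of $L$ is either an unlink or
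homotopically essential, and we do not claim it for other links. Here are two
applications.

\begin{corollary}\label{borromean}
Let $L$ be the Borromean rings.
\begin{enumerate}
\item A double cover is solvable if and only if at least two of the three
generators act non-trivially.
\item For $d\geq2$, the cyclic cover sending each generator to
$1\in\mathbb Z/d$ is solvable if and only if $d\neq3$. For $d=3$ there is a
smooth homology solution.
\end{enumerate}
\end{corollary}

\begin{corollary}\label{virtual}
Let $L$ be a $3$-component link with vanishing linking numbers, with
$\bar\mu(123)\neq0$, and with $\bar\mu(iijj)\neq0$ for all $i\neq j$. Then no
finite cover is solvable.
\end{corollary}

An example is the closure of the product of a Borromean string link with a
Whitehead string link on each pair of strands. The number three is optimal: for
links with at most two components the problem itself has a solution
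\cite{F2}, \cite{FT}, and hence so does every cover.

To prove Corollary \ref{virtual}, consider any four components of $J$. Either they
include copies of all three components of $L$, or they are $L_i,L_i',L_j,L_j'$, and
$\bar\mu(ii'jj')=\bar\mu(iijj)\neq0$ by \cite{M2}. In both cases they form an
essential link. So (a) allows at most three tails at each vertex, and (b) allows
at most two at the vertex containing the head of $e_1$. This is impossible, since
$\Gamma$ has three times as many edges as vertices.\qed

\medskip

The failure of the disk embedding conjecture was announced in two preprints of
OpenAI \cite{O1}, \cite{O2}, using specially designed disk problems. Those
statements do not address covers of the problems above, and we use no result from
them. We do borrow their framework. One cuts along $3$-manifolds bounded by tori,
as in \cite[Section 3]{K1}, deforms representations of the pieces, and truncates
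the resulting Koszul complexes by $p$th powers, so that they become finite and
self-dual. Here this is done directly over $\mathbb F_p$, without Chern--Simons
potentials. The new step is a numerical comparison of the two sides of each
$3$-manifold, which directs the edges of $\Gamma$. The idea of singling out a
strong side goes back to the work of Freedman and Lin \cite{FL} on the $A,B$-slice
problem.

Section \ref{covers} constructs the solutions, and deduces Theorem \ref{main} and
Corollary \ref{borromean} from Theorem \ref{obstruction}. Section \ref{inverses}
associates finite complexes to a hypothetical solution. Section \ref{directing}
uses them to prove Theorem \ref{obstruction}.

\section{Finite covers of the canonical problems}\label{covers}

In this section we build a $4$-manifold from a direction on $\Gamma$, by slicing
the tails at each vertex.

The manifold $\SS^0(\Wh(L))$ is obtained from the exterior of $J$ by gluing the
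boundary tori of $L_i$ and $L_i'$, interchanging meridians and longitudes
\cite[Section 3]{K1}. Thus $\SS_\Gamma$ is a union of copies $C_v$ of this exterior,
one for each vertex, glued along tori $T_e$, one for each edge. This defines the
map $\SS_\Gamma\to\Gamma$. For a half-edge $h$, let $\bar h$ be the other half of
its edge, and let $\alpha_h,\beta_h$ be its meridian and longitude. Orient the
longitudes so that $\beta_h=\alpha_{\bar h}$. This affects only the signs of
Milnor's invariants.

\begin{lemma}\label{marking}
If $N$ is a compact $4$-manifold with boundary $\SS_\Gamma$, homotopy equivalent to
$\Gamma$, then $\SS_\Gamma\to\Gamma$ extends to a homotopy equivalence
$N\to\Gamma$.
\end{lemma}

\begin{proof}
By duality and $H^3(N;\mathbb Z\pi_1N)=0$, the universal cover of $N$ has
connected boundary. So $\pi_1\SS_\Gamma\to\pi_1N$ is onto. The kernel of
$\pi_1\SS_\Gamma\to\pi_1\Gamma$ is perfect, by the Mayer--Vietoris sequence and
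the vanishing of linking numbers. It therefore dies in the free group $\pi_1N$.
The resulting surjection $\pi_1\Gamma\to\pi_1N$ of free groups of the same rank is
an isomorphism, and its inverse gives the extension.
\end{proof}

\begin{proposition}\label{construction}
Suppose that every sublink of $L$ is an unlink or is homotopically essential. A
direction satisfying {\rm(a)} gives a smooth homology solution $N$. If the
direction is admissible, then $N\simeq\Gamma$.
\end{proposition}

\begin{proof}
The hypothesis passes to $J$, so the tails at $v$ form an unlink. Let $N_v$ be the
exterior in $D^4$ of its standard slices. It is a $1$-handlebody, and its
fundamental group is free on the meridians of the tails. Its boundary is the union
of $C_v$ with one solid torus for each half-edge. The longitude bounds in the solid
torus of a tail, and the meridian bounds in that of a head. For an edge with tail
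$h$ we have $\beta_h=\alpha_{\bar h}$, so the gluing map of $T_e$ extends over
these solid tori. Gluing along them gives a smooth manifold $N$ with boundary
$\SS_\Gamma$, and a map $N\to\Gamma$.

The core of the solid torus of this edge is $\alpha_h$ at the tail. At the head it
is the null-homologous curve $\beta_{\bar h}$. By the Mayer--Vietoris sequence,
$\widetilde N$ is acyclic.

The kernel of $\pi_1N\to\pi_1\Gamma$ is normally generated by the meridians of the
tails. Assuming (b), we show by induction that they are trivial. Let $h$ be the
tail of $e_i$, and let $w$ be the vertex of $\bar h$. Killing the meridians of the
earlier tails turns $\pi_1N_w$ into the group of the unlink formed by the remaining
tails at $w$. By (b), adding $\bar h$ to it again gives an unlink. So
$\alpha_h=\beta_{\bar h}$ is trivial in $\pi_1N$. Hence $\widetilde N$ is
contractible.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
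The Hopf link has the property that each sublink is an unlink or is essential.
Taking parallel copies preserves this property. So does Bing doubling, since Bing
doubling a component of an essential link gives an essential link, by the link
composition lemma \cite{FL}. Proposition \ref{construction} now gives
$(3)\Rightarrow(1)$. The implication $(1)\Rightarrow(2)$ is trivial, and
$(2)\Rightarrow(3)$ is Theorem \ref{obstruction}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{borromean}]
Color the edges $1,2,3$ according to the circles they cover. A sublink of $J$ is
essential exactly when it contains all three colors. Condition (a) says that each
vertex $v$ has a color $c(v)$ missing from its tails. No edge of color $i$ can then
have $c=i$ at both ends. Conversely, given a function $c$ with this property,
direct the edges of color $c(v)$ at $v$ towards $v$, and call these edges
\emph{forced}. Direct the others arbitrarily. Then (a) holds. The unforced edges
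may be listed first in (b), so only the forced edges have to be ordered.

(1) If two generators act trivially, then $c$ must be constant and equal to the
third color, which is impossible. If the first two generators act non-trivially,
give the two vertices the values $1$ and $2$. No forced edge has color $3$, so (b)
holds.

(2) Now $c$ is a proper $3$-coloring of the cycle $\mathbb Z/d$. Such a coloring
exists, so there is a smooth homology solution. The forced edges with tail at $v$
have colors $c(v-1)$ and $c(v+1)$. If $d=3$, then $c(v-1),c(v),c(v+1)$ are distinct
for all $v$, and the first forced edge in any list violates (b). If $d\neq3$,
choose $c$ with $c(-1)=c(1)$, and list the forced edges in the order of their heads
$0,1,\dots,d-1$. When a vertex is reached, its remaining tails have at most one
color, so (b) holds.
\end{proof}

This also bears on the free involutions studied in \cite{K1}. The cyclic cover of
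degree $6$ is smoothly solvable, but its covering involution does not extend freely
over any solution. Indeed, the quotient would be aspherical, so its group would be
torsion-free and virtually free, hence free \cite{S}. Comparing Euler
characteristics, the quotient would solve the cover of degree $3$.

\section{Point inverses and representations}\label{inverses}

In this section we cut a homology solution $f\colon N\to\Gamma$ into pieces, and
associate a finite differential graded algebra to each piece.

A \emph{minimal} essential link is an essential link whose proper sublinks are all
homotopically trivial. Its Milnor invariants with distinct indices are well-defined
integers. Those of proper sublinks vanish, and by cyclic symmetry each component
is the last index of a non-zero one \cite{M2}. Fix a prime $p\geq5$ larger than
the absolute values of these invariants for all minimal essential sublinks of $J$.
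Put $k=\mathbb F_p$ and $t=2n$. Homology has coefficients in $k$ unless others are
indicated. Entries of $t\times t$ matrices are indexed by $a=(i,j)$, and
$a^*=(j,i)$. The elementary matrices are $E_a$.

\subsection{The pieces}
Make $f$ transverse to the midpoints of the edges, relative to the boundary
\cite[9.5]{FQ}. Let $Y_e$ be the component of the point inverse with boundary
$T_e$. It is orientable, since $H_1(\partial N;\mathbb Z/2)\to H_1(N;\mathbb Z/2)$
is onto and so $N$ is orientable. Cut $N$ along the $Y_e$. Every piece contains
some $C_v$, so the dual graph is obtained from $\Gamma$ by identifying vertices.
Its first Betti number is at most $b_1(N)=b_1(\Gamma)$, so no identifications
occur. Thus there is one connected piece $N_v\supset C_v$ for each vertex.

The map to the dual graph agrees with $f$ on the boundary. It induces $f_*$ on
fundamental groups, because $\ker f_*$ is perfect and
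$\pi_1\partial N\to\pi_1\Gamma$ is onto. So $\widetilde N$ is a tree of copies of
the $N_v$, glued along copies of the $Y_e$.

Join the tori to a base point of $C_v$ by arcs. Set $W_e=\alpha_h\vee\beta_h\subset
T_e$ and $W_v=\bigvee\alpha_h\subset C_v$, where $h$ ranges over the half-edges at
$v$ in the second formula. For $i=1,2$ put
\[
 P_i(e)=H_i(Y_e,W_e),\qquad Q_i(v)=H_i(N_v,W_v).
\]
A half-edge $h$ of $e$ at $v$ gives maps $j_h\colon P_i(e)\to Q_i(v)$. For $i=1$
this is induced by inclusion. For $i=2$, choose a Seifert surface
$\Sigma_h\subset C_v$ for $\beta_h$, and send a chain $x$ with boundary
$r\alpha_h+s\beta_h$ to $x-s\Sigma_h$.

Sum over the edges and vertices of the universal cover of $\Gamma$. The
Mayer--Vietoris maps $\bigoplus H_i(Y_e)\to\bigoplus H_i(N_v)$ are isomorphisms for
$i=1,2$. So is $\bigoplus H_1(W_e)\to\bigoplus H_1(W_v)$, where longitudes are sent
to zero. By the five lemma, the differences $j_h-j_{\bar h}$ define isomorphisms
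\[
 \Phi\colon\bigoplus P_i(e)\longrightarrow\bigoplus Q_i(v),\qquad i=1,2 .
\]
The next lemma is the usual splitting argument for a tree; compare \cite{W}.

\begin{lemma}\label{splitting}
There are decompositions $P_i(e)=V_h\oplus V_{\bar h}$, bases of the $V_h$, and
integer weights for the basis vectors, all lying in an interval
$(\Omega,2\Omega)$, with the following properties. The maps $j_h$ identify
$\bigoplus_{h\text{ at }v}V_h$ with $Q_i(v)$. For a basis vector
$y\in V_{\bar h}$, the vector $j_hy$ is a combination of basis vectors of greater
weight.
\end{lemma}

\begin{proof}
Set $V_h^0=0$. Let $V_h^{r+1}$ consist of the $x$ with
$j_{\bar h}x\in\sum_gj_gV_g^r$, where $g$ ranges over the half-edges other than
$\bar h$ at the vertex of $\bar h$. Let $V_h$ be the increasing union. Then
$x\in V_h$ exactly when $x$, placed on a lift of $e$, can be completed by finitely
many terms beyond $\bar h$ to an element whose image under $\Phi$ is supported at
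the vertex of $h$.

Splitting $\Phi^{-1}(y)$, for $y\in Q_i(v)$, according to the branches at $v$ shows
that $\bigoplus V_h\to Q_i(v)$ is onto. It is injective because $\Phi$ is. If
$x\in V_h\cap V_{\bar h}$, its two completions give an element of $\ker\Phi$, so
$x=0$. For any $x$, write $j_hx=\sum_gj_gx_g$ with $x_g\in V_g$. Then
$x-x_h\in V_{\bar h}$.

Choose bases adapted to the filtrations $V_h^r$. Give a vector which first appears
in $V_h^r$ the weight $2\Omega-r$, where $\Omega$ is large.
\end{proof}

\subsection{The algebras}
Let $X$ be $Y_e$ or $N_v$. Let $\Theta$ be the wedge of $W_e$ or $W_v$ with loops
representing the chosen basis of $P_1$ or $Q_1$. We regard $\Theta$ as a subspace,
using a mapping cylinder. Then $H_1(X,\Theta)=0$, and $H_2(X,\Theta)$ is $P_2$ or
$Q_2$. By the Burnside basis theorem, a homomorphism from $\pi_1X$ to a finite
$p$-group has the same image as its restriction to $\pi_1\Theta$. Applying this to
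a pair of homomorphisms shows that each is determined by its restriction.

Assign a $t\times t$ matrix $z_\gamma$ of variables to each circle $\gamma$ of
$\Theta$. Let $\OO$ be the polynomial ring over $k$ in all these variables, modulo
their $p$th powers, and let $\nn$ be its maximal ideal. Every element of $\nn$ has
$p$th power zero, so the variables of one such ring may be sent to arbitrary
elements of the maximal ideal of another.

The rule $\gamma\mapsto1+z_\gamma$ represents $\pi_1\Theta$ in the finite
$p$-group $1+M_t(\nn)$. By the uniqueness above, the ideals modulo which it extends
to $\pi_1X$ are closed under intersection. Let $I\subset\nn$ be the smallest one,
and let $\rho$ be the extension. Passing from $I$ to $\nn I$ is a central extension
of groups, so there is an obstruction class
\[
 o\colon H_2(X,\Theta)\longrightarrow M_t(I/\nn I).
\]
By the minimality of $I$, the entries of its values span $I/\nn I$. Lift $o$ to a
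linear map $x\mapsto f_x\in M_t(I)$. The entries of the $f_x$ generate $I$.

Adjoin to $\OO$ a matrix $\xi_x$ of exterior variables of degree one for each basis
vector $x$ of $H_2(X,\Theta)$, and put $D\xi_x=f_x$. Denote this Koszul complex by
$Z_e$ if $X=Y_e$, and by $K_v$ if $X=N_v$. The elements of $I$ are boundaries. Let
$\int$ be the coefficient of the top monomial, the product of all odd variables
and the $(p-1)$st powers of all even ones. Then $\int D=0$, and
$\langle x,y\rangle=\int xy$ is a perfect pairing.

Write $m_h$ and $l_h=m_{\bar h}$ for the matrices of $\alpha_h$ and $\beta_h$. Both
are generators of $Z_e$, while $K_v$ has only the $m_h$ as generators. The entries
of all other matrices receive the weights of Lemma \ref{splitting}.

For $Y_e$ we make a particular choice of $f$. Replace $Y_e$ by a finite $2$-complex
with one vertex, containing $\Theta$. Let $Y'$ be the $1$-skeleton together with a
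set of $2$-cells whose boundaries form a basis of $C_1(Y_e,\Theta)$. Then
$H_*(Y',\Theta)=0$, so the representation of $\pi_1\Theta$ extends uniquely to
$\rho'\colon\pi_1Y'\to1+M_t(\nn)$. The remaining $2$-cells $x$ form a basis of
$H_2(Y_e,Y')=P_2(e)$. Put $f_x=\rho'(\partial x)-1$ and extend linearly. With this
choice $GL_t(k)$ acts on the complex $Z_e$ by conjugating all the matrices.

Next we express the longitudes in terms of the meridians. The surface $\Sigma_h$
writes $\beta_h$ as a product of commutators in $\pi_1C_v$. Replace each entry of
each commutator by a word in the meridians which is equal to it modulo a deep term
of the lower central series \cite{M2}. Choose this term beyond both $2n$ and the
nilpotency class of $1+M_t(\nn)$. Call the resulting word $w_h$. We also write
$w_h$ for its value on the matrices $1+m_g$, which is given by its Magnus
expansion. Since $w_h$ is a product of commutators,
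\begin{equation}\label{two}
 \text{every monomial of $w_h-1$ involves at least two different $m_g$.}
\end{equation}

\begin{lemma}\label{maps}
For each half-edge $h$ of $e$ at $v$ there is a map of differential graded algebras
$\phi_h\colon Z_e\to K_v$ with $\phi_h(m_h)=m_h$ and $\phi_h(l_h)=w_h-1$. On the
other generators it is given by $j_h$, modulo the $m_g$ and products of two
generators. It carries $\rho_e$ to the restriction of $\rho_v$.
\end{lemma}

\begin{proof}
For the other circles $\gamma$ of $\Theta_e$, let $\phi_h(z_\gamma)$ be any lift of
$\rho_v(\gamma)-1$. Modulo $\nn^2$ and the $m_g$, the representation $\rho_v$ is the
tautological representation of $Q_1(v)$, so the linear part is $j_h$. The
restriction of $\rho_v$ to $Y_e$ extends the resulting representation of
$\Theta_e$ and has the same image. Hence $\phi_h(I_e)\subset I_v$.

These matrices lift $\rho_v$ on the graph $\Theta_v\cup\Theta_e$. The obstruction
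class of this lift restricts to $o_v$ and to $\phi_h\circ o_e$. It vanishes on
$\Sigma_h$, because a commutator in a central extension does not depend on the
lifts of its entries. So $\phi_h(f_x)\equiv f_{j_hx}$ modulo $\nn I_v$. We can
therefore send $\xi_x$ to $\xi_{j_hx}$ plus a combination of odd generators with
coefficients in $\nn$, so as to commute with $D$.
\end{proof}

\subsection{Duality on a point inverse}
Fix $h$, and write $Z=Z_e$, $m=m_h$, $l=l_h$. Let $\bar Z$ be the quotient of $Z$
by the entries of $m$ and $l$. Denote its differential by $D_0$ and its homology by
$H$. Regard elements of $Z$ as truncated polynomials in $m,l$ with coefficients in
$\bar Z$, and expand
\[
 D=D_0+\sum_a(m_aA_a+l_aB_a)+\text{terms of higher order in }m,l .
\]
Here $A_a$ and $B_a$ are the contractions with $\partial f/\partial m_a$ and
$\partial f/\partial l_a$, evaluated at $m=l=0$. They anticommute with each other
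and with $D_0$, and they are self-adjoint up to sign. Passing from $h$ to $\bar h$
interchanges $(m,A)$ and $(l,B)$.

The next lemma is where we use that $Y_e$ is a $3$-manifold. It is a form of the
classical fact that representations which extend over a $3$-manifold are isotropic
for the symplectic form \cite{G} of its boundary.

\begin{lemma}\label{isotropy}
The operator $\sum_aB_{a^*}A_a$ is zero on $H$.
\end{lemma}

\begin{proof}
Let $R=\OO/(I,m,l)$. Let $\gR=M_t(R)$ be the local system on $Y=Y_e$ given by
conjugation by $\rho$. It is trivial on $T_e$. The homology $H$ is an $R$-module,
and the free module $C^2(Y,Y';\gR)$ acts on it by contractions. If $z$ is an even
generator of $\bar Z$, then $\partial f/\partial z$ acts as
$[\partial/\partial z,D_0]$, which is zero on $H$. Let $\mathcal M$ be the quotient
of $C^2(Y,Y';\gR)$ by these vectors. The exterior algebra $\Lambda_R\mathcal M$ acts
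on $H$, so it suffices to show that $\sum_aB_{a^*}\wedge A_a=0$ in
$\Lambda^2_R\mathcal M$.

For any even generator $z$ of $Z$, the cocycle
$(\partial\rho'/\partial z)\rho'^{-1}$ on $Y'$ has coboundary
$\partial f/\partial z$ in $Y$. The pair $(Y',\Theta)$ is acyclic with coefficients
$\gR$, by Nakayama's lemma. Hence $H^2(Y',W_e;\gR)=0$, and the cocycles belonging
to generators of $\bar Z$ form a basis of $H^1(Y',W_e;\gR)$. It follows that
$\mathcal M=H^2(Y,W_e;\gR)$. Moreover $A_a$ and $B_a$ are the coboundaries of the
classes in $H^1(W_e;\gR)$ with values $(E_a,0)$ and $(0,E_a)$ on
$(\alpha_h,\beta_h)$.

Let $D^2\subset T_e$ be the disk complementary to a neighborhood of $W_e$.
Poincar\'e--Lefschetz duality identifies $\mathcal M$ with $H_1(Y,D^2;\gR)$. It
takes $A_a$ to $\pm\beta_h\otimes E_a$ and $B_a$ to $\pm\alpha_h\otimes E_a$, with
signs independent of $a$. The chain complex of $(Y,D^2)$ can be taken free and
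starting in degree one. So the identity of $\mathcal M$ is a class
$\psi\in H^1(Y,D^2;\operatorname{Hom}_R(\gR,\mathcal M))$. Take its cup square using
the invariant pairing
\[
 (\psi_1,\psi_2)\longmapsto\sum_a\psi_1(E_{a^*})\wedge\psi_2(E_a)\in
 \Lambda^2_R\mathcal M .
\]
Its value on $T_e$ is $\pm2\sum_aB_{a^*}\wedge A_a$. This is zero because $T_e$
bounds $Y$, and $p$ is odd.
\end{proof}

\section{Directing the edges}\label{directing}

In this section we prove Theorem \ref{obstruction}. We assign a number
$q_h\in\mathbb Z\cup\{\pm\infty\}$ to each half-edge. Roughly, it measures how
nearly the meridian can be deformed to first order, as it can be when $Y_e$ is a
solid torus in which $\beta_h$ bounds. Duality shows that $q_h>-\infty$ on at least
one side of each edge. An essential sublink at a vertex passes a strictly greater
value across an edge. The side with the larger value will be the tail.

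All elements are taken homogeneous in the exterior degree. The signs denoted $\pm$
depend only on degrees and on the ordering of the variables.

\subsection{Gates}
Put $\mtop=\prod_am_a^{p-1}$ and $\ltop=\prod_al_a^{p-1}$. They have degree
$\tau=t^2(p-1)$. The \emph{level} of a monomial of $Z$ is its total degree in $m,l$
minus $\tau$. Level $\omega$ pairs only with level $-\omega$.

Let $\delta_h\in\bar Z$ be the top monomial in the variables belonging to the two
spaces $V_h$ (for $i=1,2$). Let $d_h$ be its exterior degree, and let
$\epsilon_h(\theta)$ be the coefficient of $\delta_h$ in $\theta$. Let
$F_h^s\subset\bar Z$ be spanned by the monomials whose weight is at least the
weight of $\delta_h$ plus $s$. Let $F_h^sH$ consist of the classes of cycles in
$F_h^s$. Since $\delta_h\delta_{\bar h}$ is the top monomial up to sign,
\[
 (F_h^s)^\perp=F_{\bar h}^{1-s},\qquad (F_h^sH)^\perp=F_{\bar h}^{1-s}H .
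\]
The second equality follows from the first, because the cycles are the annihilator
of the boundaries.

Let $h$ be a half-edge at $v$. The \emph{gate} $G_h$ takes one input $x_g$ from the
algebra of each other half-edge $g$ at $v$. Its output lies in the algebra of the
edge of $h$, and is defined by
\[
 \langle G_h((x_g)_{g\neq h}),x_h\rangle=\int\prod_{g\text{ at }v}\phi_g(x_g)
 \qquad\text{for all }x_h .
\]
We regard the output as an element at $\bar h$. Up to signs, $G_h$ is a chain map.
Setting all $m_g$ and $l_g$ to zero gives in the same way a chain map $\bar G_h$ on
the algebras $\bar Z$.

A \emph{plug} at $h$ is a cycle $b_h\in\mtop Z$ of degree $d_h$ which is congruent
modulo $l$ to $\mtop\bar b_h$, with $\bar b_h\in\delta_h+F_h^1$. Expanding
$Db_h=0$ shows that $\bar b_h$ is a $D_0$-cycle, and that its class is killed by
all $B_a$.

\begin{lemma}\label{gates}
\begin{enumerate}
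\item If $\theta_g\in F_g^{s_g}$ and $s=\sum s_g$, then
\[
 \bar G_h((\theta_g))\in\pm\prod_g\epsilon_g(\theta_g)\,\delta_{\bar h}
 +F_{\bar h}^{s+1}.
\]
\item On homology, $\bar G_h$ vanishes if the input at some $g$ is in the image of
an operator $A_a$ of $g$. Its values are killed by the operators $A_a$ of $h$.
\item Plugs exist, and $G_h$ takes plugs to a plug at $\bar h$, up to sign.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We use Lemmas \ref{splitting} and \ref{maps}, and work modulo the meridians. A
product of two generators has weight greater than $2\Omega$. So $\phi_g$ takes a
generator from $V_g$ to the corresponding generator plus terms of greater weight,
and a generator from $V_{\bar g}$ to terms of greater weight. Consider monomials
$\theta_g$, one for every $g$ at $v$, whose total weight is at least that of the
$\delta_g$. Then $\int\prod\phi_g(\theta_g)$ is $\pm1$ if each $\theta_g=\delta_g$,
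and is zero otherwise. Dualizing gives (1).

(2) Take $D_0$-cycles $\theta_g$ for all $g$ at $v$. Put
$x_{g_0}=(\mtop/m_a)\theta_{g_0}$ for one index $g_0$, and $x_g=\mtop\theta_g$ for
the others. Expand $\int D\prod\phi_g(x_g)=0$. The terms containing some $l_g$
vanish by \eqref{two}. What remains says that the integral defining $\bar G_h$ is
zero when $\theta_{g_0}$ is replaced by $A_a\theta_{g_0}$.

(3) Start with the elements $\delta_h$, and apply the maps $\pm\bar G_h$ repeatedly,
at all half-edges at once. By (1) the results stay in $\delta_h+F_h^1$. Their
boundaries have degree $d_h-1$, so $\epsilon_h$ vanishes on them. By (1) again, if
these boundaries all lie in $F^s$ at one step, they lie in $F^{s+1}$ at the next.
So we eventually obtain $D_0$-cycles $\theta_h\in\delta_h+F_h^1$.

Now consider any inputs $x_g\in\mtop Z$, congruent modulo $l$ to
$\mtop\bar x_g$. By \eqref{two}, their product in $K_v$ is killed by the entries of
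every $w_g-1$, including $w_h-1$. Hence the output lies in $\ltop_hZ$ and depends
only on the $\bar x_g$. Modulo $m_h$ it is $\pm\ltop_h\bar G_h((\bar x_g))$. Apply
this to the inputs $\mtop\theta_g$, and to their boundaries, which vanish modulo
$l$. We find that $\pm G_h((\mtop\theta_g))$ is a plug. The same argument applies
when the inputs are plugs.
\end{proof}

\subsection{Probes}
Put $\mathcal A_h=F_h^0H+\sum_aA_aH$.

\begin{defi}
A \emph{probe} at $h$ is an element $\eta\in Z$ of degree $d_h$ and level
$\geq-1$ with two properties. First, $D\eta$ has level $\geq1$. Second, the
coefficients $\theta_a\in\bar Z$ of the monomials $\mtop/m_a$ in $\eta$, which are
then cycles, represent classes in $\mathcal A_h$. The \emph{symbol} of $\eta$ is
the matrix $u$ with entries $u_a=\langle\theta_a,\bar b_{\bar h}\rangle$.
\end{defi}

The class of $\bar b_{\bar h}$ is killed by the $A_a$. So $u_a=\pm\epsilon_h(\theta)$
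for any cycle $\theta\in F_h^0$ whose class is congruent to that of $\theta_a$
modulo the images of the $A_b$. In particular the symbol does not depend on the
plug.

Fix $s_0$ with $F_h^{s_0}=0$ for all $h$. For $q\leq s_0$, say that a probe has
\emph{quality} $q$ if the coefficients of the level one part of $D\eta$, which are
$D_0$-cycles, represent classes in $F_h^qH$. For $q>s_0$, say that it has quality
$q$ if $D\eta$ has level $\geq q-s_0+1$. Quality $q+1$ implies quality $q$. Every
probe has some quality, and a probe of sufficiently high quality is a cycle.

The symbols of the probes of quality $q$ form a subspace $U_h^q\subset M_t(k)$. The
action of $GL_t(k)$ preserves levels and weights, and it fixes $\mtop$ and
$\delta_h$. So $U_h^q$ is invariant under conjugation.

An invariant subspace either consists of scalars or contains $\slt$. Indeed, a
non-scalar matrix has a conjugate with a non-zero off-diagonal entry. Since
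$p\geq5$, the action of the diagonal matrices isolates the corresponding $E_a$, and
the conjugates of $E_a$ span $\slt$. Define
\[
 q_h=\sup\{q:\slt\subset U_h^q\}\in\mathbb Z\cup\{\pm\infty\}.
\]

\begin{lemma}\label{dichotomy}
For each edge, $q_h>-\infty$ or $q_{\bar h}>-\infty$.
\end{lemma}

\begin{proof}
Let $U_h$ be the space of all symbols at $h$. We show that $U_{\bar h}$ contains
the annihilator of $U_h$ under the trace form. This suffices, since the annihilator
of a space of scalars contains $\slt$.

Consider $d_1=\sum_a(m_aA_a+l_aB_a)$, acting on truncated polynomials in $m,l$ with
coefficients in $H$. Suppose that $\eta$ has level $\geq-1$ and $D\eta$ has level
$\geq1$. Then the level $-1$ part of $\eta$ represents a $d_1$-cycle. Conversely,
every $d_1$-cycle of level $-1$ arises in this way. Let
$\mathcal C\subset H^{t^2}$ consist of the tuples of coefficients of the
$\mtop/m_a$ in such $d_1$-cycles. All the subspaces below are graded, so we may
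keep to the required exterior degrees.

Suppose that $\sum_ac_au_a=0$ for all $u\in U_h$. Then the tuple
$(c_a\bar b_{\bar h})_a$ annihilates $\mathcal C\cap\mathcal A_h^{t^2}$, so it lies
in $\mathcal C^\perp+(\mathcal A_h^\perp)^{t^2}$. Since
$\mathcal A_h^\perp=F_{\bar h}^1H\cap\bigcap_b\ker A_b$, there is a tuple
$(\theta'_a)\in\mathcal C^\perp$ with
\[
 \theta_a'\in c_a\bar b_{\bar h}+F_{\bar h}^1H,\qquad A_b\theta_a'=0
 \quad\text{for all }a,b .
\]
The element $x=\sum_am_a\ltop\,\theta_a'$ has level $1$ and annihilates all
$d_1$-cycles. Hence $x=d_1y$ for some $y$ of level $0$.

Put $\Delta=\sum_aB_{a^*}\,\partial/\partial m_a$. By Lemma \ref{isotropy},
$d_1\Delta+\Delta d_1=\sum_aB_{a^*}A_a=0$. Therefore
$d_1\Delta y=-\ltop\sum_aB_{a^*}\theta_a'$. Using $A_b\theta_a'=0$, we conclude that
\[
 \Delta y+\sum_a(\ltop/l_{a^*})\,\theta_a'
\]
is a $d_1$-cycle of level $-1$. Its coefficient at $\ltop/l_{a^*}$ is $\theta_a'$
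plus an element of $\sum_bB_bH$. It thus gives a probe at $\bar h$ whose symbol is
the transpose of $\pm c$.
\end{proof}

\subsection{Essential sublinks}
Let $S$ be a minimal essential sublink at a vertex $v$, with $r$ components. Since
the linking numbers vanish, $r\geq3$. We will put plugs at the half-edges outside
$S$, which has the effect of setting $m_g=0$ for $g\notin S$.

\begin{lemma}\label{count}
For $g\in S$ let $x_g$ be a monomial in the entries of $m_g,l_g$, of level
$\omega_g$. Suppose that $\prod_{g\in S}\phi_g(x_g)\neq0$ after setting $m_g=0$ for
$g\notin S$. Let $g_0\neq g_1$ be in $S$, with $\omega_{g_0}\geq1$ and
$\omega_g\geq-1$ for $g\neq g_0,g_1$. Then
\[
 \omega_{g_1}\leq1-2\omega_{g_0}.
\]
If $\omega_{g_1}=-1$, then $x_{g_0}$ has the form $\mtop l_a$, and every other
$x_g$ has the form $\mtop/m_{a_g}$.
\end{lemma}

\begin{proof}
Put $\omega=\omega_{g_0}$, and choose a non-zero term in the expansion of the
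product. In it, each factor from $l_g$ has been replaced using a monomial of the
Magnus expansion of $w_g-1$. Call this monomial a \emph{word rooted at $g$}. Let
$\nu_g$ be the number of letters $m_g$ in all the words, minus the number of words
rooted at $g$. The term has degree $\tau+\omega_g+\nu_g$ in the entries of $m_g$, so
\[
 \nu_g\leq-\omega_g .
\]
At least $\omega$ words are rooted at $g_0$, and every word has at least two
letters. The proper sublinks of $S$ are homotopically trivial. So a word rooted at
$g$ contains $m_g$, or repeats a letter, or else is \emph{full}: it contains each of
the other $r-1$ letters exactly once.

Suppose that some word is full. Summing over $g$ gives
\[
 (r-2)+(\omega-1)\leq\sum_g\nu_g\leq-\omega+(r-2)-\omega_{g_1},
\]
which is the asserted inequality. If $\omega_{g_1}=-1$, equality holds throughout.
Then $\omega=1$, there is just one word, it is rooted at $g_0$, and all other levels
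are $-1$. This gives the stated forms.

Suppose that no word is full. Discard the words containing the letter of their own
root; this does not increase any $\nu_g$. For each remaining word, draw an arrow
from its root to the index of a repeated letter. If $g$ has $i_g$ incoming and
$o_g$ outgoing arrows, then $2i_g-o_g\leq-\omega_g$. For $g\neq g_0,g_1$ this
implies $o_g\geq i_g$, and for $g_0$ it implies $o_g-i_g\geq\omega$. Hence
$i_{g_1}-o_{g_1}\geq\omega$, and
$\omega_{g_1}\leq o_{g_1}-2i_{g_1}\leq-2\omega$.
\end{proof}

For $h\in S$, the full words of $w_h$ define a multilinear function of matrices
$u_g$, $g\in S\smallsetminus h$:
\[
 \Psi((u_g))=\sum\bar\mu(g_1\dots g_{r-1}h)\,u_{g_1}\cdots u_{g_{r-1}},
\]
summed over the orderings of $S\smallsetminus h$. Choose an ordering whose
coefficient is non-zero in $k$, and put $u_{g_i}=E_{(i,i+1)}$. The value is a
non-zero multiple of $E_{(1,r)}$. By invariance, the span of the values of $\Psi$
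on traceless matrices contains $\slt$.

\begin{lemma}\label{improve}
Let $h\in S$. For $g\in S\smallsetminus h$, let $\eta_g$ be probes of quality $q$
with symbols $u_g$. Let $\eta'$ be the output of $G_h$ on these probes and on plugs
at the half-edges outside $S$.
\begin{enumerate}
\item $\eta'$ is a probe at $\bar h$ with symbol $u'=\pm\Psi((u_g))$. Its level
$-1$ part is $\sum_a(\ltop_h/l_{h,a})\theta_a'$, where the class of $\theta_a'$ lies
in $\pm u'_a\bar b_{\bar h}+F_{\bar h}^1H$ and is killed by the operators $A_b$ of
$h$.
\item After adding an element of level one, $\eta'$ has quality $q+1$.
\end{enumerate}
Consequently $q_{\bar h}\geq1+\min_{g\in S\smallsetminus h}q_g$.
\end{lemma}

\begin{proof}
Pair $\eta'$ with $x_h\theta$, where $\theta\in\bar Z$ and $x_h$ is a monomial in
$m_h,l_h$ of level $\geq1$. Apply Lemma \ref{count} with $g_0=h$. The result is
zero unless $x_h=\mtop l_a$, and then only the coefficients $\theta_{g,a_g}$ of
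$\mtop/m_{a_g}$ in the $\eta_g$ contribute. In that case the product is a multiple
of $\prod_g\mtop_g$, taken over all $g$ at $v$, so the integral reduces to the one
defining $\bar G_h$. Thus $\eta'$ has level $\geq-1$, and its level $-1$ part has
the stated form, with
\[
 \theta_a'=\pm\sum_{(a_g)}\Psi((E_{a_g}))_a\;
 \bar G_h\big((\theta_{g,a_g})_{g\in S\smallsetminus h},(\bar b_g)_{g\notin S}\big).
\]
By Lemma \ref{gates}(2), in homology we may replace the $\theta_{g,a_g}$ by cycles
in $F_g^0$. Lemma \ref{gates}(1) and (2) then give the assertions about
$\theta'_a$.

The element $D\eta'$ is a signed sum of outputs in which one $\eta_g$ is replaced by
$D\eta_g$. Suppose that all $D\eta_g$ have level $\geq\omega\geq1$. Lemma
\ref{count}, with $g_0=g$ and $g_1=h$, shows that $D\eta'$ has level
$\geq2\omega-1$. This completes the proof of (1). It also proves (2) for $q>s_0$,
where we may take $\omega=q-s_0+1\geq2$.

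Let $q\leq s_0$. By the last statement of Lemma \ref{count}, the coefficients of
the level one part of $D\eta'$ are combinations of values of $\bar G_h$. In each of
them one input is a level one coefficient $\zeta$ of some $D\eta_g$. The others
are the $\theta_{g',a_{g'}}$ and the $\bar b_{g'}$. The class of $\zeta$ has a
representative in $F_g^q$. This has degree $d_g-1$, so $\epsilon_g$ vanishes on it.
By Lemma \ref{gates}(1) and (2), the output class lies in $F_{\bar h}^{q+1}H$. This
proves (2) for $q<s_0$. For $q=s_0$ the level one part of $D\eta'$ is a
$D_0$-boundary, and we remove it by adding an element of level one to $\eta'$.
\end{proof}

\begin{lemma}\label{torus}
It is impossible that $q_g=\infty$ for all $g\in S$.
\end{lemma}

\begin{proof}
Suppose otherwise, and choose $h\in S$. Apply Lemma \ref{improve} to probes which
are cycles, chosen so that $u'$ is not scalar. The output $\eta'$ is a cycle. Choose
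$u\in\slt$ not commuting with $u'$, and a probe $\eta$ at $h$ with symbol $u$ which
is a cycle. Only the level $-1$ parts contribute to $\int m_al_b\,\eta\eta'$, so
Lemma \ref{improve}(1) gives
\[
 \int m_al_b\,\eta\eta'=\pm\langle\theta_a,\theta_b'\rangle=\pm u_au_b' .
\]
The loops $\alpha_h$ and $\beta_h$ commute in $\pi_1Y_e$. So the entries of
$ml-lm$ lie in $I$ and are boundaries. Their products with the cycle $\eta\eta'$
have integral zero. Therefore $uu'-u'u=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{obstruction}]
Direct each edge so that its tail $h$ satisfies $q_h\geq q_{\bar h}$. By Lemma
\ref{dichotomy}, $q_h>-\infty$ for every tail.

Suppose that the tails at some vertex contain a minimal essential sublink $S$.
Choose $h\in S$ with the least $q_h$. Lemma \ref{improve} gives
$q_h\geq q_{\bar h}\geq q_h+1$. So $q_g=\infty$ for all $g\in S$, contrary to Lemma
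\ref{torus}. This proves (a).

Now let $\Gamma$ be solvable. By Lemma \ref{marking} we may assume that
$\widetilde N$ is simply connected. Try to construct the list in (b) one edge at a
time. If this fails, there is a non-empty set $\mathcal E$ of edges such that the
head of each of them forms an essential link with the tails of $\mathcal E$ at its
vertex. By (a), any minimal essential sublink of this link contains the head.
Lemma \ref{improve} therefore applies to every tail of $\mathcal E$, with probes
at tails of $\mathcal E$ as inputs. The least value $q$ of $q_h$ on these tails
satisfies $q\geq q+1$, so $q=\infty$.

Let $\mathcal Z_h^0$ be the space of cycles of degree $d_h$. Let
$\mathcal Z_{\bar h}^{s+1}$ be spanned by the outputs of $G_h$ on inputs from the
$\mathcal Z_g^s$. By induction, using Lemmas \ref{gates}(3) and \ref{improve}(1),
every $\mathcal Z_h^s$ contains a plug. If $h$ is a tail of $\mathcal E$, it also
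contains probes with all symbols in $\slt$. Fix such a tail $h$. For a probe $\eta$
with symbol $u$ we have $\int m_a\eta\,b_{\bar h}=\pm u_a$. So for every $s$,
\begin{equation}\label{nonzero}
 \int m_{h,a}\,xy\neq0\qquad\text{for some $a$, $x\in\mathcal Z_h^s$ and
 $y\in\mathcal Z_{\bar h}^s$.}
\end{equation}

We show that this is false for large $s$. We may take $x$ and $y$ to be iterated
outputs of gates, with cycles as the initial inputs. These gates are indexed by the
vertices of a finite subtree $\Lambda_s$ of the universal cover of $\Gamma$,
centered at a lift of the edge of $h$. Let $X_s\subset\widetilde N$ be the union of
the corresponding pieces. For large $s$, the loop $\alpha_h$ on the central edge is
null-homotopic in $X_s$.

Let $K$ be the tensor product of the algebras $K_v$ over the vertices of
$\Lambda_s$. For an edge $e=\{g,\bar g\}$ of $\Lambda_s$, let
$\kappa_e\in Z_e\otimes Z_e$ be the element dual to the pairing. It is a cycle, and
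it is killed by $z\otimes1-1\otimes z$ for every $z\in\OO_e$. By the definition of
the gates, the integral in \eqref{nonzero} equals
\begin{equation}\label{network}
 \pm\int_Km_{h,a}\;\chi\prod_e(\phi_g\otimes\phi_{\bar g})(\kappa_e),
\end{equation}
where the cycle $\chi$ is the product of the images of the initial inputs.

In the degree zero part of $K$, let $\mathcal J$ be the ideal generated by all
$\phi_g(z)-\phi_{\bar g}(z)$ for the edges of $\Lambda_s$. Modulo
$\mathcal J+\sum I_v$, the representations $\rho_v$ agree on the groups
$\pi_1Y_e$. By van Kampen's theorem they combine to a representation of $\pi_1X_s$,
which takes $\alpha_h$ to $1+m_h$. Hence $m_{h,a}\in\mathcal J+\sum I_v$. The ideal
$\mathcal J$ kills the product in \eqref{network}, and the ideals $I_v$ consist of
boundaries. So \eqref{network} is zero. This contradicts \eqref{nonzero}, and
proves (b).
\end{proof}

\end{document}
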